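# Cleanness and Lusztig's multiplicity theorem for all disconnected reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lusztig proved that the coefficients relating character sheaves on a component of a reductive group to Hecke algebra characters are constants, assuming cleanness and quasi-rationality. We remove both assumptions. We prove that cuspidal local systems are clean on every component of every reductive group, in every characteristic. We also prove that every admissible complex is a character sheaf, and we determine Lusztig's sign $\mathrm{sgn}_A$. The proofs treat all types and characteristics at once.

## 1. Introduction

Let $G$ be a possibly disconnected reductive group over an algebraically closed field $k$. Let $D$ be a connected component of $G$ and $W$ the Weyl group of $G^0$. We write [I]–[X] for the parts of Lusztig's series *Character sheaves on disconnected groups*.

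Suppose for the moment that $k=\bar{\mathbb F}_p$, and let $n$ be prime to $p$. We use the following objects from [VII, §34].

- $\mathbf H_n$ is the Hecke algebra over $\mathbb Z[v,v^{-1}]$ with basis $\tilde T_w1_\lambda$. Here $w\in W$, and $\lambda$ is the class of a Kummer local system $\mathcal L$ on a maximal torus with $\mathcal L^{\otimes n}$ trivial. The algebra $\mathbf H_n^D$ is obtained by adjoining an element $\tilde T_{\underline D}$.
- $\mathfrak U$ is the field generated by all roots of unity, and $\spadesuit$ is its complex conjugation, extended to $\mathfrak U(v)$ by $v^\spadesuit=v$.
- The $E_u$ are the simple modules of $\mathbf H_n$ at $v=1$, over $\mathfrak U$, that extend to $\mathbf H_n^D$, each with a chosen extension. Their generic deformations are $E_u^v$.
- $\mathcal I_n$ is the set of character sheaves on $D$ occurring in the complexes $\bar K^{\mathbf s,\mathcal L}$ (recalled in §2) with $\mathcal L^{\otimes n}$ trivial.

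For $A\in\mathcal I_n$ there are unique rational functions $b^v_{A,u}\in\mathfrak U(v)$ such that

$$\sum_j(-v)^jv^{-\dim G}\,(A:{}^pH^j\bar K^{\mathbf s,\mathcal L})=\sum_u b^v_{A,u}\,\mathrm{tr}(C^{\mathbf s}_{\underline D\lambda}\tilde T_{\underline D},E^v_u)\tag{1}$$

for all $\mathbf s,\mathcal L$ [VII, 34.19]. The elements $C^{\mathbf s}_\lambda\in\mathbf H_n$ are recalled in §6.

### Previous results

The main theorem of [VII], Theorem 35.23, says that $b^v_{A,u}$ is a rational multiple of a root of unity under two hypotheses.

- **$D$ is clean.** For every parabolic $P\subset G^0$ with $N_DP\ne\emptyset$, every cuspidal character sheaf on $N_DP/U_P$ vanishes outside one isolated stratum.
- **$E_u$ is quasi-rational.** On each class of the equivalence relation $\asymp$ of [VII, 32.26], the traces $\mathrm{tr}(\tilde T_w1_\lambda,E_u)$ are integer multiples of one root of unity.

For $D=G^0$, cleanness and the equality of admissible complexes and character sheaves were established case by case by Lusztig [L86], Shoji [Sh], Ostrik [Os] and Lusztig [L12]. The last step relies on computer calculations. See [L26] for a recent survey.

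For general $D$, Lusztig proved a quasi-rationality property for certain extensions of irreducible Weyl groups [VIII, §39]. He proved cleanness and a parity property for *unipotent* character sheaves, under an assumption on the characteristic [X]. I know of no earlier result covering all components and all character sheaves.

### New results

**Theorem A.** *Let $k$, $G$ and $D$ be arbitrary.*

(a) *Every cuspidal complex on $D$ is strongly cuspidal and clean. In particular, $D$ is clean.*

(b) *The admissible complexes on $D$ are exactly the character sheaves on $D$.*

Put $m_A(w,\lambda)=\sum_j(-1)^j(A:{}^pH^jK^{w,\mathcal L})$, with $K^{w,\mathcal L}$ as in §2.

**Theorem B.** *Let $k=\bar{\mathbb F}_p$. Let $G$, $D$, $n$, $A\in\mathcal I_n$ and $u$ be arbitrary.*

(a) *The function $b^v_{A,u}$ is constant, equal to*

$$b_{A,u}=\frac1{|W|}\sum_{(w,\lambda):\ w\underline D\lambda=\lambda}m_A(w,\lambda)\,\mathrm{tr}(\tilde T_{w\underline D}1_\lambda,E_u)^\spadesuit .$$

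*In particular, $|W|\,b_{A,u}$ is a cyclotomic integer.*

(b) *If $E_u$ is quasi-rational, then $|W|\,b_{A,u}$ is an integer multiple of a root of unity.*

(c) *If $A$ is a constituent of ${}^pH^j\bar K^{\mathbf s,\mathcal L}$, then $j\equiv\dim\operatorname{supp}A\pmod 2$. Thus the sign of [VII, 35.18] is $\mathrm{sgn}_A=(-1)^{\operatorname{codim}\operatorname{supp}A}$.*

Theorem B contains [VII, 35.23]. Section 7 shows that quasi-rationality can fail. For such modules we prove (a), but we do not claim the conclusion of (b).

Theorem A also removes the cleanness hypotheses from [VII, 33.3, 33.7, 35.18]. Combined with the basis theorem for admissible complexes [IV, §21], it gives the following: for any Frobenius map $F$ with $F(D)=D$, the characteristic functions of the $F$-stable character sheaves on $D$ form a basis of the $G^{0F}$-invariant functions on $D^F$.

The main new tool is Theorem 3.1. Equivariant localization shows that the equivariant Ext groups of a cuspidal sheaf are bounded, and Artin vanishing then forces them into degree zero.

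## 2. Conventions and quoted facts

Complexes are bounded constructible complexes of $\bar{\mathbb Q}_l$-sheaves, and Tate twists are omitted. We write $\mathbb D$ for Verdier duality, $\mathcal D_\Gamma(X)$ for the equivariant derived category, and $\mathrm{Ext}_\Gamma$ for its Ext groups. A simple perverse sheaf *occurs* in $K$ if it is a constituent of some ${}^pH^jK$.

We may assume that $D$ generates $G$. Let $Z$ be the identity component of the centre of $G$.

**Restriction and induction.** Let $P=LU_P$ be a parabolic of $G^0$ with $N_DP\neq\emptyset$, and put $\delta=N_DP\cap N_DL$. Then $N_DP=\delta U_P$. Let $i:N_DP\to D$ be the inclusion and $\pi:N_DP\to\delta$ the projection. Put $\mathrm{res}_P=\pi_!i^*$.

An object $\mathcal F\in\mathcal D_L(\delta)$ defines a complex $\tilde{\mathcal F}$ on $\{(g,xP):x^{-1}gx\in N_DP\}$ with stalks $\mathcal F_{\pi(x^{-1}gx)}$. Put

$$\mathrm{ind}_P\mathcal F=\mathrm{pr}_{1!}\tilde{\mathcal F}[2\dim U_P]\in\mathcal D_{G^0}(D).$$

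This functor has left adjoint $\pi_!i^*$ and right adjoint $\pi_*i^!$.

**Cuspidal complexes.** An isolated stratum $S\subset D$ is an orbit of $Z\times G^0$, acting by translation and conjugation. A *cuspidal complex* is a perverse sheaf $A=IC(\bar S,\mathcal E)[\dim S]$ such that:

- $\mathcal E$ is an irreducible local system, equivariant for $(z,h):g\mapsto z^Nhgh^{-1}$ for some $N$ invertible in $k$;
- $\mathrm{res}_PA\in{}^p\mathcal D^{\le-1}$ for all $P\ne G^0$.

By [V, 23.3(a)], the second condition says that $\mathcal E$ is a cuspidal local system. The complex $A$ is *strongly cuspidal* if these restrictions vanish, and *clean* if $A|_{\bar S\setminus S}=0$. An *admissible complex* is a simple summand of some $\mathrm{ind}_PA_0$, where $A_0$ is a cuspidal complex on $\delta$.

We use the following facts.

**(Q1)** The dual of a cuspidal complex is cuspidal [V, 23.1(a)].

**(Q2)** For $A_0$ cuspidal, $\mathrm{ind}_PA_0$ is a semisimple perverse sheaf. Its simple summands have support of dimension $\dim\operatorname{supp}A_0+2\dim U_P$ [I, 3.13, 5.7].

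**(Q3)** Character sheaves are admissible [VI, 30.6].

**(Q4)** Suppose $Z=1$. Then $\bar S$ is a finite union of $G^0$-classes $O$, and $\bar S\cap\delta$ is a finite union of $L$-classes $c$. For $y\in c$ we have $\dim(O\cap yU_P)\le\frac12(\dim O-\dim c)$. See [I, 4.2, 6.2] and [V, 23.2].

**Character sheaves** [VI, §28]. Fix a Borel subgroup $B=TU$ of $G^0$ and $d\in N_DB\cap N_DT$. Let $\mathcal B$ be the flag variety. For $w\in W$ put

$$Y_w=\{(B',x)\in\mathcal B\times D:\mathrm{pos}(B',xB'x^{-1})=w\},$$

with projection $\pi_w:Y_w\to D$. The fibre of $Y_w$ over $B\in\mathcal B$ is $U\dot wdTU$. Let $\psi$ be the map from this fibre to $T$ that sends $U\dot wdtU$ to $t$.

If $\mathcal L$ is a Kummer local system on $T$ fixed by $\dot wd$, then $\psi^*\mathcal L$ extends to a $G^0$-equivariant local system $\tilde{\mathcal L}$ on $Y_w$. Put $K^{w,\mathcal L}=\pi_{w!}\tilde{\mathcal L}$.

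For a sequence $\mathbf s=(s_1,\dots,s_r)$ of simple reflections, put

$$\bar Y_{\mathbf s}=\{(B_0,\dots,B_r,x):\mathrm{pos}(B_{i-1},B_i)\in\{1,s_i\},\ x\in D,\ xB_0x^{-1}=B_r\}.$$

This variety is smooth of dimension $\dim G+r$ and projective over $D$. If $\dot s_1\cdots\dot s_rd$ fixes $\mathcal L$, there is a similar local system $\tilde{\mathcal L}$ on the open set where all $B_{i-1}\ne B_i$. When $\mathbf s$ is a reduced word for $w$, this open set is $Y_w$.

Let $\bar{\mathcal L}=IC(\bar Y_{\mathbf s},\tilde{\mathcal L})$. Its direct image on $D$ is the semisimple complex $\bar K^{\mathbf s,\mathcal L}$. The character sheaves are the simple perverse sheaves occurring in these complexes. For $k=\bar{\mathbb F}_p$, the relative hard Lefschetz theorem [BBD, 5.4.10] gives

$${}^pH^{\dim G+r-j}\bar K^{\mathbf s,\mathcal L}\cong{}^pH^{\dim G+r+j}\bar K^{\mathbf s,\mathcal L}.\tag{2}$$

## 3. A vanishing theorem

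Let a connected reductive group $\Gamma$ act on a smooth irreducible affine variety $X$. For a cocharacter $\gamma$ of $\Gamma$, let $X^\gamma$ be its fixed locus. Let $i:X^+\to X$ be the closed set where $\lim_{t\to0}\gamma(t)x$ exists, and let $\pi:X^+\to X^\gamma$ be the limit map.

Call an equivariant perverse sheaf $A$ *null* if $\pi_!i^*A=0$ for every nontrivial $\gamma$.

**Theorem 3.1.** *If $A$ is null and $\mathcal F$ is any $\Gamma$-equivariant perverse sheaf on $X$, then*

$$\mathrm{Ext}^j_\Gamma(A,\mathcal F)=\mathrm{Ext}^j_\Gamma(\mathcal F,A)=0\qquad\text{for }j>\dim X-\dim\Gamma .$$

*Proof.* We treat $\mathrm{Ext}_\Gamma(A,\mathcal F)$. The same argument applies with the two sheaves exchanged.

*Step 1: localization* (compare [AB]). Let $T$ be a maximal torus of $\Gamma$. The ring $R=H^*_T(\mathrm{pt})$ is the ring of polynomial functions on $\mathfrak t=X_*(T)\otimes\bar{\mathbb Q}_l$. Fix $0\ne\xi\in\mathfrak t$.

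Call a $T$-equivariant complex $K$ *$\xi$-torsion* if $r\cdot\mathrm{id}_K=0$ for some homogeneous $r\in R$ with $r(\xi)\ne0$. This property is preserved by $f^*$ and $f_!$ for equivariant maps $f$. It is also preserved by cones: if $r$ and $r'$ kill two terms of a triangle, then $rr'$ kills the third.

We claim that $A$ is $\xi$-torsion. The set $\Lambda=\{\chi\in X^*(T):\chi(\xi)=0\}$ is a proper saturated sublattice. Choose generators $f_1,\dots,f_m$ of $k[X]$ that are $T$-eigenvectors, of weights $\chi_1,\dots,\chi_m$. Choose a nontrivial cocharacter $\gamma$ orthogonal to $\Lambda$ with $\langle\chi_j,\gamma\rangle\ne0$ whenever $\chi_j\notin\Lambda$. Then $X^\gamma$ is the common zero set of the $f_j$ with $\chi_j\notin\Lambda$.

On $\{f_j\ne0\}$ the equivariant line bundle attached to $\chi_j$ is trivial, so its Chern class $\chi_j\in R$ acts by zero. Stratifying, we see that every $T$-equivariant complex on a locally closed $T$-stable subset of $X\setminus X^\gamma$ is $\xi$-torsion.

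Now consider the triangle

$$(\pi|_{X^+\setminus X^\gamma})_!\,(A|_{X^+\setminus X^\gamma})\longrightarrow\pi_!i^*A\longrightarrow A|_{X^\gamma}.$$

The first term is $\xi$-torsion and the second is zero. So $A|_{X^\gamma}$ is $\xi$-torsion. The same holds for $A|_{X\setminus X^\gamma}$, and the claim follows.

*Step 2: boundedness.* By Step 1, the annihilator $I\subset R$ of $\mathrm{id}_A$ has no zero in $\mathfrak t\setminus\{0\}$. By the Nullstellensatz, $R/I$ is finite-dimensional.

The spectral sequence $R\otimes\mathrm{Ext}^*(A,\mathcal F)\Rightarrow\mathrm{Ext}^*_T(A,\mathcal F)$ shows that $\mathrm{Ext}^*_T(A,\mathcal F)$ is a finitely generated $R$-module. It is killed by $I$, so it is finite-dimensional. By the Leray–Hirsch theorem for $\Gamma/T$, the space $\mathrm{Ext}^*_\Gamma(A,\mathcal F)$ embeds in it.

We may assume that $\mathrm{Ext}^*_\Gamma(A,\mathcal F)\ne0$. Let $e$ be its top degree.

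*Step 3: forgetting equivariance.* The fibration of $\Gamma$ over its flag variety shows that the top nonzero degree of $H^*(\Gamma)$ is $\dim\Gamma$. Since $\Gamma$ is connected, the torsor $X\to[X/\Gamma]$ gives a spectral sequence

$$E_2^{a,b}=\mathrm{Ext}^a_\Gamma(A,\mathcal F)\otimes H^b(\Gamma)\ \Rightarrow\ \mathrm{Ext}^{a+b}(A,\mathcal F).$$

No nonzero differential enters or leaves the corner term $E_2^{e,\dim\Gamma}$. Hence $\mathrm{Ext}^{e+\dim\Gamma}(A,\mathcal F)\ne0$.

*Step 4: Artin vanishing.* We have $R\mathcal Hom(A,\mathcal F)=\Delta^!(\mathbb DA\boxtimes\mathcal F)$, where $\Delta$ is the diagonal. The diagonal is locally cut out by $\dim X$ equations, so this complex lies in ${}^p\mathcal D^{\le\dim X}$ [BBD, 4.1.10].

Since $X$ is affine, it follows that $\mathrm{Ext}^j(A,\mathcal F)=0$ for $j>\dim X$ [BBD, 4.1.1]. Thus $e+\dim\Gamma\le\dim X$. ∎

**Corollary 3.2.** *Suppose that $\dim X=\dim\Gamma$ and that $A$ is simple and null.*

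(a) *If $Y\subset X$ is closed, $\Gamma$-stable and does not contain $\operatorname{supp}A$, then $A|_Y=0$.*

(b) *For $K\in\mathcal D_\Gamma(X)$, the sheaf $A$ occurs in $K$ if and only if $H^*_c(X,\mathbb DA\otimes K)\ne0$.*

*Proof.* By Theorem 3.1, equivariant Ext groups between $A$ and any equivariant perverse sheaf vanish outside degree $0$. By dévissage,

$$\dim\mathrm{Ext}^j_\Gamma(A,K)=(A:{}^pH^jK)=\dim\mathrm{Ext}^{-j}_\Gamma(K,A).$$

For (a), let $\iota:Y\to X$ be the inclusion. Then $A$ does not occur in $\iota_*\iota^*A$. Hence $\mathrm{End}_\Gamma(\iota^*A)=\mathrm{Hom}_\Gamma(A,\iota_*\iota^*A)=0$.

For (b), the space $H^*_c(X,\mathbb DA\otimes K)$ is dual to $\mathrm{Ext}^*(K,A)$. This vanishes if and only if $\mathrm{Ext}^*_\Gamma(K,A)$ does, because the lowest nonzero term of $H^*_\Gamma(\mathrm{pt})\otimes\mathrm{Ext}^*(K,A)\Rightarrow\mathrm{Ext}^*_\Gamma(K,A)$ survives. ∎

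## 4. Proof of Theorem A(a)

Let $A=IC(\bar S,\mathcal E)[\dim S]$ be a cuspidal complex on $D$.

### 4.1. Reduction to $Z=1$

Let $T'$ be the largest quotient torus of $G^0$ on which $d$ acts trivially. Then $Z\to T'$ is an isogeny. Define $\phi:D\to T'$ by sending $hd$ to the image of $h$. This map is invariant under conjugation by $G^0$ and constant on cosets of connected unipotent subgroups. Let $\rho:D\to D/Z$ be the quotient map.

The $N$-torsion subgroup of $Z$ acts on the irreducible local system $\mathcal E$ by a character. So the restriction of $\mathcal E$ to each $Z$-orbit is a multiple of one fixed Kummer local system on $Z$.

Kummer local systems on a torus are classified by its character lattice tensored with a divisible group. Hence this local system is the pullback of a Kummer local system $\mathcal K$ on $T'$. Then $\mathcal E\otimes\phi^*\mathcal K^{-1}$ descends to $S/Z$, and

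$$A=\Theta(A')[\dim Z],\qquad\text{where }\Theta=\phi^*\mathcal K\otimes\rho^*(-).$$

The functor $\Theta[\dim Z]$ is t-exact, kills no nonzero complex, and commutes with parabolic restriction. So $A'$ is a cuspidal complex on $D/Z$. If $A'$ is clean and strongly cuspidal, so is $A$.

From the definitions we also have

$$\Theta(\bar K_{D/Z}^{\mathbf s,\mathcal L'})\cong\bar K_D^{\mathbf s,\mathcal L},\qquad\mathcal L=\mathcal K|_T\otimes\rho^*\mathcal L'.\tag{3}$$

The centre of $G/Z$ is finite. We may therefore assume that $Z=1$.

### 4.2. Strong cuspidality

Let $\Gamma=G^0$ act on $X=D$ by conjugation. Let $\gamma$ be a nontrivial cocharacter with $D^\gamma\ne\emptyset$. Since $Z=1$, $\gamma$ is not central in $G^0$. So $\gamma$ and $-\gamma$ define proper opposite parabolics $P$ and $Q$, with common Levi $L$.

Writing $D=yG^0$ with $y\in D^\gamma$, we see that $D^\gamma=\delta$, and that the attracting and repelling sets are $N_DP$ and $N_DQ$. Every proper $P$ with $N_DP\ne\emptyset$ arises in this way: take $\gamma$ to be the sum of the coroots of the roots of $U_P$. Thus "null" means "strongly cuspidal".

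**Lemma 4.1.** *We have $\mathrm{res}_PA=0$.*

For connected groups this follows from the exactness of parabolic restriction [BY].

*Proof.* Let $M\in\mathcal D_L(\delta)$ be the image of $A$ under the right adjoint $\pi_*i^!$ of $\mathrm{ind}_Q$. Braden's theorem [Br, Ri] identifies $\pi_*i^!$ for the repelling set with $\pi_!i^*$ for the attracting set. So the underlying complex of $M$ is $\mathrm{res}_PA$, and $M\in{}^p\mathcal D^{\le-1}$.

Suppose $M\ne0$. Let $\mathcal F={}^pH^aM$ be its lowest nonzero perverse cohomology sheaf, so that $a\le-1$. By adjunction there is a nonzero map

$$(\mathrm{ind}_Q\mathcal F)|_{\bar S}[-a]\to A|_{\bar S}.$$

This is impossible if $(\mathrm{ind}_Q\mathcal F)|_{\bar S}\in{}^p\mathcal D^{\le0}$, which we now prove.

The sheaf $\mathcal F$ is supported on $\bar S\cap\delta$, a finite union of $L$-classes $c$. Its restriction to $c$ lies in degrees $\le-\dim c$. Let $O\subset\bar S$ be a class and $g\in O$. Put

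$$\mathcal P_{g,c}=\{xQ:x^{-1}gx\in cU_Q\}.$$

Compute the dimension of $\{(g',xQ):g'\in O,\ x^{-1}g'x\in cU_Q\}$ using its two projections. By (Q4),

$$\dim O+\dim\mathcal P_{g,c}\le\dim U_Q+\dim c+\tfrac12(\dim O-\dim c).$$

So $\mathcal P_{g,c}$ contributes to the stalk of $\mathrm{ind}_Q\mathcal F$ at $g$ only in degrees at most

$$2\dim\mathcal P_{g,c}-\dim c-2\dim U_Q\le-\dim O.$$

There are finitely many classes $O$, so this is the required support condition. ∎

### 4.3. Cleanness

The variety $D$ is smooth and affine, of dimension $\dim G^0$. By Lemma 4.1, $A$ is null. Corollary 3.2(a), with $Y=\bar S\setminus S$, shows that $A$ is clean.

Now let $Z$ be arbitrary, and let $A$ be a cuspidal character sheaf. By (Q3), $A$ is a summand of some $\mathrm{ind}_PA_0$ with $A_0$ a cuspidal complex. Hence $\mathrm{Hom}(\mathrm{res}_PA,A_0)\ne0$. Cuspidality forces $P=G^0$, so $A$ is a cuspidal complex and is clean.

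Applying this to each $N_DP/U_P$ shows that $D$ is clean. ∎

## 5. Proof of Theorem A(b)

By (Q3), it suffices to prove the first assertion below. The second will give Theorem B(c).

**Proposition 5.1.** *Every admissible complex $A$ is a constituent of some ${}^pH^j\bar K^{\mathbf s,\mathcal L}$. If $k=\bar{\mathbb F}_p$, we can arrange that $j\equiv\dim\operatorname{supp}A\pmod2$.*

*Proof.*

*Step 0: reductions.* Let $A$ be a summand of $\mathrm{ind}_PA_0$, with $A_0$ cuspidal. Suppose that $A_0[-j]$ is a summand of $\bar K_\delta^{\mathbf s,\mathcal L}$, where $\mathbf s$ consists of simple reflections of $L$.

For a point of $\bar Y_{\mathbf s}$, all the $B_i$ lie in a unique conjugate of $P$, and $x$ normalizes that conjugate. Base change therefore gives

$$\mathrm{ind}_P\bar K_\delta^{\mathbf s,\mathcal L}=\bar K_D^{\mathbf s,\mathcal L}[2\dim U_P].$$

So $A$ occurs in degree $j+2\dim U_P$. By (Q2) we may assume that $A$ is cuspidal, and by (3) that $Z=1$. Put $A^\vee=\mathbb DA$. It is strongly cuspidal by (Q1) and Lemma 4.1.

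*Notation.* The group $N=N_G(T)$ acts on $V=X_*(T)\otimes\mathbb R$ through a finite group, permuting the Weyl chambers. Let $\mathfrak c$ be the dominant chamber. For $\nu\in N$, let $\ell(\nu)$ be the number of root hyperplanes separating $\mathfrak c$ from $\nu\mathfrak c$.

We have $G=\bigsqcup_{\nu\in N}U\nu U$. For $x\in D$ put

$$h(x)=H^*_c(xU,A^\vee).$$

By equivariance, $h(x)\cong h(\nu)$ for $x\in U\nu U$, and $H^*_c(U\nu U,A^\vee)\cong h(\nu)[-2\ell(\nu)]$.

*Step 1: some $h(x)$ is nonzero* (as in [MV]). Let $\sigma:\{(B',y):y\in U_{B'}\}\to G^0$ be the Springer map. If $h$ vanished identically, then $H^*_c(xU_{B'},A^\vee)=0$ for all $x$ and $B'$. Hence

$$H_c^*(G^0,l_x^*A^\vee\otimes\sigma_!\bar{\mathbb Q}_l)=0,\qquad\text{where } l_x(y)=xy.$$

A shift of the skyscraper sheaf at $1$ is a direct summand of $\sigma_!\bar{\mathbb Q}_l$. So all stalks of $A^\vee$ would vanish, which is absurd.

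Let $m$ be the least length of an element $\nu\in N\cap D$ with $h(\nu)\ne0$. Let $\Sigma$ be the set of such elements of length $m$. It is stable under conjugation by $T$.

*Step 2: cyclic shifts* (compare [DL, 1.6]). *Suppose $\nu_1\nu_2\in\Sigma$, where $\nu_1,\nu_2\in N$, one of them lies in $G^0$, and $\ell(\nu_1)+\ell(\nu_2)=m$. Then $\nu_2\nu_1\in\Sigma$.*

The multiplication map $U\nu_1U\times U\nu_2U\to U\nu_1\nu_2U$ is a $U$-torsor. So the pullback of $A^\vee$ under $(a,b)\mapsto ab$ has nonzero compactly supported cohomology. By equivariance, it is isomorphic to the pullback under $(a,b)\mapsto ba$.

Fibre the product by the sets $aU\times\{b\}$. We find that $h(ba)\ne0$ for some $a\in U\nu_1U$ and $b\in U\nu_2U$.

If $\ell(\nu_2\nu_1)<m$, then $ba$ lies in a Bruhat cell of length $<m$, contradicting minimality. So $\ell(\nu_2\nu_1)=m$ and $ba\in U\nu_2\nu_1U$. Thus $\nu_2\nu_1\in\Sigma$.

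*Step 3: every $\nu\in\Sigma$ has $V^\nu=0$.* We use a discrete version of the gradient flow of He and Nie [HN].

Call a chamber $a\mathfrak c$, with $a\in N\cap G^0$, *good* if $a^{-1}\nu a\in\Sigma$. The chamber $\mathfrak c$ is good.

Suppose that $e$ lies in a good chamber $a\mathfrak c$, and that the segment $[e,\nu e]$ meets the chamber $aa'\mathfrak c$. The segment crosses each root hyperplane at most once. So, with $\nu'=a^{-1}\nu a$,

$$\ell(a')+\ell(a'^{-1}\nu')=\ell(\nu').$$

By Step 2, the chamber $aa'\mathfrak c$ is good.

The operator $\theta=(2+\nu)/3$ on $V$ is invertible, and its powers converge to the projection onto $V^\nu$. Suppose $V^\nu\neq0$. Avoiding countably many proper subspaces, choose $e\in\mathfrak c$ such that all $\theta^je$ are regular and $\lim\theta^je\ne0$. By induction, each $\theta^je$ lies in a good chamber. So the limit lies in the closure of a good chamber.

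After conjugating, we obtain $\nu'\in\Sigma$ fixing a nonzero dominant vector. Since $Z=1$, this vector is not central. It therefore defines a proper parabolic $P\supset B$ normalized by $\nu'$. Then $\nu'U$ is fibred by $U_P$-cosets in $N_DP$, and strong cuspidality gives $h(\nu')=0$. This is a contradiction.

*Step 4: if $\nu\in\Sigma$ and $\nu\in\dot wdT$, then $A$ occurs in $K^{w,\mathcal L}$ for some $\mathcal L$.*

By Step 3, $\vartheta(t)=\nu^{-1}t\nu t^{-1}$ is an isogeny of $T$. The map $\psi$ intertwines conjugation by $t$ with translation by $\vartheta(t)$. So the cohomology sheaves of $\psi_!(A^\vee|_{U\nu TU})$ are local systems trivialized by $\vartheta$. They are therefore direct sums of Kummer local systems fixed by $\nu$.

These sheaves are not all zero, since $h(\nu)\ne0$. Choose $\mathcal L$ so that $\mathcal L^{-1}$ is a summand of the top one, in degree $j$ say. Then

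$$H_c^{j+2\dim T}(U\nu TU,\ A^\vee\otimes\psi^*\mathcal L)\ne0 .$$

Thus the direct image with compact support of $\pi_w^*A^\vee\otimes\tilde{\mathcal L}$ under $Y_w\to\mathcal B$ is nonzero. Its cohomology sheaves are equivariant, hence constant. Taking top degrees again gives $H^*_c(D,A^\vee\otimes K^{w,\mathcal L})\ne0$. Now apply Corollary 3.2(b).

*Step 5: passage to $\bar K$.* Let $\mathbf s$ be a reduced word for $w$. The map

$$(B_0,\dots,B_m,x)\mapsto(B_0,\dots,B_m,xU_{B_0})$$

on $\bar Y_{\mathbf s}$ is an affine space bundle. The local system $\tilde{\mathcal L}$ is a pullback under this map, and hence so is $\bar{\mathcal L}$.

On $\bar Y_{\mathbf s}\setminus Y_w$, the relative position of $B_0$ and $xB_0x^{-1}$ has length $<m$. So $H^*_c(xU_{B_0},A^\vee)=0$ there. Hence the cone $K'$ of $K^{w,\mathcal L}\to\bar K^{\mathbf s,\mathcal L}$ satisfies $H^*_c(D,A^\vee\otimes K')=0$. By Corollary 3.2(b), $A$ does not occur in $K'$. Thus

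$$(A:{}^pH^jK^{w,\mathcal L})=(A:{}^pH^j\bar K^{\mathbf s,\mathcal L})\quad\text{for all }j.\tag{4}$$

Together with Step 4, this proves the first assertion.

*Step 6: parity.* Let $k=\bar{\mathbb F}_p$, and let $\epsilon$ be the automorphism of $W$ induced by $d$. We adapt the argument of [L12, 2.3].

Any $w$ can be brought to minimal length in its $\epsilon$-conjugacy class by steps $w\mapsto sw\epsilon(s)$ that do not increase length [GKP, HN]. If such a step changes $w$, then $\ell(sw)<\ell(w)$ or $\ell(w\epsilon(s))<\ell(w)$, by the exchange condition. So the step is a cyclic shift as in Step 2. We may therefore choose $\nu\in\Sigma$ with $w$ of minimal length in its class. The class is elliptic by Step 3.

For such $w$, the variety $Y_w$ is affine when $G^0$ is semisimple [L11, 0.3(c)]. By base change from the quotient of $G$ by the centre of $G^0$, the morphism $\pi_w$ is affine in general. Artin vanishing gives ${}^pH^jK^{w,\mathcal L}=0$ for $j<\dim G+m$. By (2) and (4), $A$ occurs in $\bar K^{\mathbf s,\mathcal L}$ exactly in degree $\dim G+m$.

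A linear map $f$ of finite order on $V$ has determinant $(-1)^{\dim V-\dim V^f}$. Apply this to $\nu$ and to $d$. Since $\det w=(-1)^m$ and $V^\nu=0$, we get $m\equiv\dim V^d\pmod2$.

For $g\in S$, Spaltenstein's formula [Sp, II.10.15] reads

$$\dim Z_{G^0}(g)=\dim V^d+2\dim\mathcal B^g.$$

Hence $\dim S=\dim G-\dim Z_{G^0}(g)\equiv\dim G+m\pmod2$. ∎

## 6. Proof of Theorem B

Choose a finite field of definition large enough for the conventions of [VII, §35]. By Theorem A(a), $D$ is clean. So the following two results of Lusztig, which assume cleanness but not quasi-rationality, hold for $D$.

- [VII, 35.18(a)] The parity of the integers $j$ for which $A$ is a constituent of some ${}^pH^j\bar K^{\mathbf s,\mathcal L}$, with $\mathcal L^{\otimes n}$ trivial, depends only on $A$.
- [VII, 35.19(g)] For every $u$,

$$\sum_{A\in\mathcal I_n}b^v_{A,u}\,(b^v_{A,u})^\spadesuit=1.\tag{5}$$

Part (c) follows from the first result and Proposition 5.1, after enlarging $n$ if necessary.

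For (a), embed $\mathfrak U$ in $\mathbb C$ and regard $b_A(v)=b^v_{A,u}$ as a rational function on $\mathbb P^1(\mathbb C)$. We show that it has no poles.

*Step 1: $b_A(v^{-1})=b_A(v)$.* Let $\mathbf s$ have length $r$, and multiply (1) by $v^{-r}$. By (2), the left side becomes invariant under $v\mapsto v^{-1}$.

By definition, $v^{-r}C^{\mathbf s}_{\underline D\lambda}$ is a product of $r$ factors. Each factor is $(\tilde T_s+v^{-1})1_\mu$ with $s\in W_\mu$, or $\tilde T_s1_\mu$ with $s\notin W_\mu$. Here $W_\mu$ is the reflection subgroup attached to $\mu$. These factors, and $\tilde T_{\underline D}$, are fixed by the bar involution of [VII, 34.4].

The module $E_u^v$ is obtained from a module defined over $\mathfrak U$ through the homomorphism $\Phi$ of [VII, 34.1]. The coefficients of $\Phi$ on the canonical basis are sums of structure constants of that basis, so they are bar-invariant. Hence bar-invariant elements of $\mathbf H_n^D$ have traces on $E_u^v$ that are invariant under $v\mapsto v^{-1}$.

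The uniqueness of the coefficients in (1) now gives the claim.

*Step 2: there are no poles on $\mathbb R\cup\{\infty\}$ or on the unit circle.* We have $b_A^\spadesuit(z)=\overline{b_A(\bar z)}$. For real $z$ this equals $\overline{b_A(z)}$. For $|z|=1$ it equals $\overline{b_A(z^{-1})}$, which is again $\overline{b_A(z)}$ by Step 1.

So on both sets, (5) gives $\sum_A|b_A(z)|^2=1$ away from finitely many points. Each $b_A$ is bounded there, and so has no pole there.

*Step 3: there are no poles at $z\in\mathbb C^*$ with $|z|\ne1$.* By [VII, 34.19(b)],

$$b^v_{A,u}=\frac1{f_u^v\dim E_u}\sum_{w,\lambda}\zeta^A(\tilde T_w1_{\underline D\lambda}[D])\ \mathrm{tr}(\tilde T_{w\underline D}1_\lambda,E_u^v)^\spadesuit.\tag{6}$$

Here $\zeta^A$ is the linear form whose values are the left sides of (1), and $f^v_u$ is the Schur element for the form $\tau(\tilde T_w1_\lambda)=\delta_{w,1}$. The sum is a Laurent polynomial. So it suffices to show that $f_u^v$ does not vanish at $z$.

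The zeros of Poincaré polynomials of Weyl groups are roots of unity. By [VII, 34.12(a)] and the matrix decomposition in [VII, 34.7–34.10], the specialization of $\mathbf H_n$ at $v=z$ is therefore semisimple. By [VII, 34.1(c)], $\Phi$ specializes to an isomorphism, so $E_u^v$ specializes to a simple module.

The form $\tau$ remains nondegenerate [VII, 34.13(a)]. Schur elements of a semisimple symmetric algebra are nonzero, so $f_u^v(z)\ne0$.

By Steps 2 and 3, $b_A$ has no poles. Hence it is constant.

*Step 4: the value.* At $v=1$, the algebra $\mathbf H_n$ is the crossed product of $W$ with the algebra spanned by the $1_\lambda$. The trace of its regular representation is $|W|\tau$. Thus $f_u^1\dim E_u=|W|$.

Also $\zeta^A(\tilde T_w1_{\underline D\lambda}[D])$ specializes at $v=1$ to $m_A(w,\lambda)$ if $w\underline D\lambda=\lambda$, and is zero otherwise [VI, 31.7]. Setting $v=1$ in (6) gives the formula in (a). The traces in it are character values of finite groups, hence cyclotomic integers.

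Finally, the pairs $(w\underline D,\lambda)$ with $m_A(w,\lambda)\ne0$ lie in a single $\asymp$-class [VII, 32.26(b)]. So (b) follows from (a). ∎

## 7. Quasi-rationality can fail

Let $p\ne3$, and let $\omega\in\mathbb C$ be a primitive cube root of unity. Embed

$$\Omega=\{(a_1,a_2,a_3)\in\mu_3^3:a_1a_2a_3=1\}$$

in the centre of $SL_3(\mathbb C)^3\times SL_6(\mathbb C)$ by $a\mapsto(a_1,a_2,a_3,a_1/a_2)$. The cyclic permutation $\epsilon$ of the first three factors preserves the image, because $a_1/a_2=a_2/a_3$. Let $G^0$ be the group over $k$ dual to the quotient by $\Omega$, and let $D=G^0\epsilon$.

Take $n=3$. Let $\lambda$ correspond to the image of $(s,s,s,s\oplus s)$ in the dual torus, where $s=\mathrm{diag}(1,\omega,\omega^2)$. Then $W_\lambda=\langle t_0,t_1,t_2\rangle\cong(\mathbb Z/2)^3$. The stabilizer of $\lambda$ in $W\rtimes\langle\epsilon\rangle$ is

$$W_\lambda\rtimes(\Omega\rtimes\langle\epsilon\rangle).$$

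Here $\Omega$ permutes the $t_i$ cyclically through $a_1/a_2$, and $\epsilon$ fixes them.

Let $\Delta\subset\Omega$ be the diagonal. Let $\chi$ be a character of $W_\lambda\times\Delta\times\langle\epsilon\rangle$ that is faithful on $\Delta$, equal to $-1$ on $t_0$, and trivial on $t_1,t_2,\epsilon$. Induce $\chi$ to the stabilizer.

The resulting three-dimensional representation $E$ is irreducible on $W_\lambda\rtimes\Omega$, since it consists of three distinct characters of $W_\lambda$ permuted transitively. So $E=1_\lambda E_u$ for some $u$ and some choice of extension.

If $a\in\Omega\setminus\Delta$, then $a^{-i}\epsilon a^i=\epsilon z^i$ for a generator $z$ of $\Delta$. So the traces of $\epsilon t_0,\epsilon t_1,\epsilon t_2$ on $E$ are $-2,-2\omega,-2\omega^2$ in some order.

These three elements lie in one $W_\lambda$-coset, so they give $\asymp$-equivalent pairs. Changing the extension multiplies all three traces by the same scalar. Hence $E_u$ is not quasi-rational for any choice of extension. Theorem B(a) thus covers modules to which [VII, 35.23] does not apply even when cleanness is known.

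## References

- [I]–[X] G. Lusztig, *Character sheaves on disconnected groups, I–X*, Represent. Theory 7–13 (2003–2009). Part VII is arXiv:math/0412168.
- [AB] M. Atiyah, R. Bott, *The moment map and equivariant cohomology*, Topology 23 (1984).
- [BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).
- [BY] R. Bezrukavnikov, A. Yom Din, *On parabolic restriction of perverse sheaves*, Publ. RIMS 57 (2021).
- [Br] T. Braden, *Hyperbolic localization of intersection cohomology*, Transform. Groups 8 (2003).
- [DL] P. Deligne, G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).
- [GKP] M. Geck, S. Kim, G. Pfeiffer, *Minimal length elements in twisted conjugacy classes of finite Coxeter groups*, J. Algebra 229 (2000).
- [HN] X. He, S. Nie, *Minimal length elements of finite Coxeter groups*, Duke Math. J. 161 (2012).
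- [L86] G. Lusztig, *Character sheaves, V*, Adv. Math. 61 (1986).
- [L11] G. Lusztig, *On certain varieties attached to a Weyl group element*, Bull. Inst. Math. Acad. Sinica 6 (2011), arXiv:1012.2074.
- [L12] G. Lusztig, *On the cleanness of cuspidal character sheaves*, Moscow Math. J. 12 (2012), arXiv:1101.0752.
- [L26] G. Lusztig, *A survey of character sheaves*, arXiv:2606.13545.
- [MV] I. Mirković, K. Vilonen, *Characteristic varieties of character sheaves*, Invent. Math. 93 (1988).
- [Os] V. Ostrik, *A remark on cuspidal local systems*, Adv. Math. 192 (2005).
- [Ri] T. Richarz, *Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles*, J. Algebraic Geom. 28 (2019).
- [Sh] T. Shoji, *Character sheaves and almost characters of reductive groups, I, II*, Adv. Math. 111 (1995).
- [Sp] N. Spaltenstein, *Classes unipotentes et sous-groupes de Borel*, Lecture Notes in Math. 946, Springer, 1982.
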